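\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{note}[theorem]{Note}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\lt}{\operatorname{lt}}
\newcommand{\la}{\lambda}

\title{On monochromatic values of multilinear polynomials in fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center} Annotation. \end{center}

{\it\small
Colour an infinite field with finitely many colours. Can one choose $a_1,\dots,a_m$ so that their sums and products have the same colour as mixed expressions like $a_1(a_2+a_3)$, $a_1a_2+a_3$ and $a_1a_2+a_2a_3+a_3a_1$? We prove that one can. The result holds for every finite family of multilinear forms with leading coefficient $1$, and for a wider class which contains all sums of products of sums of distinct variables. In a large finite field, in particular in $\Z/p\Z$, a positive proportion of all $m$--tuples have this property.
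}

\section{Introduction.}

An {\it $r$--colouring} of a set is a map from it to $[r]=\{1,\dots,r\}$. A finite family $\cF$ of polynomials in $m$ variables is {\it partition regular} over a ring if, for each finite colouring of the ring, there is a point $a$ at which the values $F(a)$, $F\in\cF$, are non--zero and of one colour. Schur's theorem says that $\{x,y,x+y\}$ is partition regular over $\Z$. Linear families are well understood through the work of Rado and Deuber (see \cite{Deuber,GRS}).

Families which use both addition and multiplication are much harder. The basic problem, due to Hindman \cite{Hindman}, concerns $\{x,y,x+y,xy\}$ and, more generally, all subset sums and subset products of $m$ variables. Shkredov \cite{Shkredov} found $x,x+y,xy$ in dense subsets of $\Z/p\Z$ and asked whether, for colourings, $y$ can be added. Green and Sanders \cite{GS} showed that it can, for a positive proportion of all pairs. The family $\{x,x+y,xy\}$ was treated in infinite fields by Bergelson and Moreira \cite{BM} and in $\N$ by Moreira \cite{Moreira}. Bowen and Sabok \cite{BS} obtained $\{x,y,x+y,xy\}$ in $\Q$, and Alweiss \cite{Alweiss} passed to any number of variables.

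\begin{theorem}[Alweiss]\label{t:Alweiss}
For every $m$, the family of all $\sum_{i\in S}x_i$ and $\prod_{i\in S}x_i$, $\emptyset\ne S\subseteq[m]$, is partition regular over $\Q$.
\end{theorem}

A recent preprint \cite{OpenAI} proves the same statement over $\N$.

Sums and products are the forms of lowest and highest degree among the multilinear forms in given variables, and it is natural to ask for all such forms at once. The argument of \cite{Alweiss} also controls some sums of monomials, but the largest variable always occurs in just one of them. Monochromatic products of sums are known when the factors are taken from separate groups of variables (see \cite[Section 7.1]{DiNasso}). Here we allow every variable to play every role.

Order the monomials in $x_1,\dots,x_m$ lexicographically, comparing the exponents of $x_m$ first. Call a polynomial {\it admissible} if for some $j$ it has the form
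\begin{equation}\label{f:adm}
 F=x_j\,R(x_1,\dots,x_{j-1})+P(x_1,\dots,x_{j-1}),
\end{equation}
where $R$ is a non--zero form (possibly a constant) whose leading monomial is squarefree, and $P$ is any polynomial with $P(0)=0$. Every non--constant form with squarefree leading monomial is admissible. In particular, every non--constant multilinear form is admissible. Our main result is the following.

\begin{theorem}\label{t:main}
Let $K$ be an infinite field and let $\cF\subseteq K[x_1,\dots,x_m]$ be a finite family of admissible polynomials. For every finite colouring of $K$ there is $a\in K^m$ such that the values $F(a)$, $F\in\cF$, are distinct and non--zero, and the colour of $F(a)$ depends only on the leading coefficient of $F$.

In particular, every finite family of admissible polynomials with leading coefficient $1$ is partition regular over $K$.
\end{theorem}

The dependence on the leading coefficient cannot be removed: for $\la\ne0,1$ there is a $3$--colouring of $K^*$ which separates every $y$ from $\la y$. In finite fields we obtain the right order of magnitude for the number of solutions.

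\begin{theorem}\label{t:finite}
Let $\cF\subseteq\Z[x_1,\dots,x_m]$ be a finite family of admissible polynomials with leading coefficient $1$, and let $r\ge1$. There are $\delta>0$ and $q_0$ such that, for every prime power $q\ge q_0$ and every $r$--colouring of $\F_q$, at least $\delta q^m$ points $a\in\F_q^m$ make the set $\{F(a):F\in\cF\}$ monochromatic.
\end{theorem}

These theorems contain Theorem \ref{t:Alweiss} and the theorem of Green and Sanders. For constant $R$ they give the versions over fields of Deuber's theorem and of its polynomial extension \cite{BJM}. Here are some further consequences. Each of them also holds in large finite fields, for a positive proportion of all points.

\begin{corollary}\label{c:sps}
For every $m$ and every finite colouring of an infinite field there are distinct non--zero $a_1,\dots,a_m$ such that all the elements
$$
 \sum_i\ \prod_j\ \sum_{l\in S_{ij}}a_l
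$$
have one colour. Here $(S_{ij})$ runs over all non--empty systems of pairwise disjoint non--empty subsets of $[m]$.
\end{corollary}

Indeed, if the largest variable of such an expression has its index in $S_{11}$, then (\ref{f:adm}) holds with $R=\prod_{j\ge2}\sum_{l\in S_{1j}}x_l$. For $m=3$ the corollary covers everything that can be built with $+$ and $\times$ using each variable at most once. We have not found even this case in the literature.

The numbers $x+y$ and $xy$ are the elementary symmetric functions of $x$ and $y$, and this reading of Hindman's problem extends as well.

\begin{corollary}\label{c:sym}
Let an infinite field be finitely coloured, and let $m\ge1$.

$(1)$ There are distinct non--zero $a_1,\dots,a_m$ such that all elementary symmetric functions of positive degree of all subsets of $\{a_1,\dots,a_m\}$, whenever they are not identically zero, have one colour.

$(2)$ There is an $m\times m$ matrix whose minors, of all orders, are non--zero and have one colour.
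\end{corollary}

For (2), order the entries row by row. The leading term of each minor is then the product of its diagonal entries.

Theorem \ref{t:main} does not hold over $\N$ (see Note \ref{n:integers}). So, unlike Theorem \ref{t:Alweiss}, it is not a consequence of a corresponding statement about integers.

The proof adds variables one at a time and uses no harmonic analysis. To remove the term $P$ in (\ref{f:adm}) we use Alweiss's idea of combining shifts, supplied by the polynomial van der Waerden theorem, with compensating dilations. The main new difficulty is the sums inside $R$. They can be removed if $R$ is homogeneous, but the usual Ramsey argument for products replaces the variables by monomials of different degrees and so destroys homogeneity. We therefore alternate the two operations, arranging the variables in layers and substituting only monomials of equal degree. The scalar factors which appear along the way are removed with a minimal idempotent.

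\section{The proof of the main result.}

Fix an infinite field $K$ and a number of colours $r$. Put $L_n=K(x_1,\dots,x_n)$, $L_0=K$ and $L=\bigcup_nL_n$. For a finite set $S$ write $x_S=\prod_{i\in S}x_i$. Let $\cH_n^e$ be the $K$--vector space consisting of $0$ and the quotients of two forms in $x_1,\dots,x_n$ whose degrees differ by $e$. Its elements are called homogeneous of degree $e$. Let $\cH_n^{>e}$ be the linear span of the spaces $\cH_n^k$, $k>e$.

We need versions of the polynomials in (\ref{f:adm}) with denominators. Put $\cR_0=K^*$ and
\begin{align*}
 \cR_j&=\cR_{j-1}\cup\{x_jR+H:\ R\in\cR_{j-1},\ H\in\cH_{j-1}^{\deg R+1}\},\\
 \cA_n&=\{x_jR+P:\ 1\le j\le n,\ R\in\cR_{j-1},\ P\in\cH_{j-1}^{>0}\}.
\end{align*}
The elements of $\cR_n$ are non--zero and homogeneous of degree between $0$ and $n$, and $\cR_n\setminus K^*\subseteq\cA_n$. The representation $x_jR+P$ is unique, so we can define the {\it leading term} by $\lt\la=\la$ for $\la\in K^*$ and $\lt(x_jR+P)=x_j\lt R$. For $F\in\cA_n$ we have $\lt F=\la x_S$ with $S\ne\emptyset$, and we call $\la$ the leading coefficient. By induction, every form with squarefree leading monomial lies in some $\cR_n$. Hence every admissible polynomial in $m$ variables lies in $\cA_m$, and $\lt$ is its usual leading term.

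A $K$--embedding $\sigma:L_n\to L$ is {\it triangular} if there are $i_1<\dots<i_n$ such that
\begin{equation}\label{f:triang}
 \sigma x_j=A_jx_{i_j}+B_j,\qquad A_j,B_j\in L_{i_j-1},\quad A_j\ne0 .
\end{equation}
Any elements of this form are algebraically independent, so they do define an embedding. A composition of triangular embeddings is triangular. Both theorems will be deduced from the following intermediate result.

\begin{theorem}\label{t:formal}
Let $c_0$ be an $r$--colouring of $L$ and let $\cF\subseteq\cA_m$ be finite. Then there is a triangular $\sigma:L_m\to L$ such that $c_0(\sigma F)$, $F\in\cF$, depends only on the leading coefficient of $F$.
\end{theorem}

We use the polynomial Hales--Jewett theorem of Bergelson and Leibman \cite{BL}, in the form given by Walters \cite{Walters}.

\begin{theorem}\label{t:PHJ}
For every finite set $A$ and all $D,\rho\ge1$ there is $N$ with the following property. Let the maps $w:[N]\sqcup[N]^2\sqcup\dots\sqcup[N]^D\to A$ be coloured with $\rho$ colours. Then there are a map $w$ and a non--empty $\gamma\subseteq[N]$ such that the $|A|^D$ maps obtained from $w$ by making it constant on each of $\gamma,\gamma^2,\dots,\gamma^D$ have one colour.
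\end{theorem}

\begin{corollary}\label{c:vdW}
Let $\psi$ be a finite colouring of a $K$--vector space $V$, and let $Q_1,\dots,Q_s$ be polynomials in one variable with coefficients in $V$ and zero constant terms. Then there are $v\in V$ and $d\in K^*$ such that $\psi(v+Q_i(d))=\psi(v)$ for all $i$.
\end{corollary}

\begin{proof}
Let $A$ consist of $0$ and the coefficients of the $Q_i$, and let $D$ bound their degrees. Since $K$ is infinite, there are $d_1,\dots,d_N\in K$ with no vanishing non--empty subsum. Give a map $w$ the colour of the vector $\sum d_{l_1}\cdots d_{l_k}\,w(l_1,\dots,l_k)$, summed over the whole domain of $w$. Apply Theorem \ref{t:PHJ}. Take $d=\sum_{l\in\gamma}d_l$, and let $v$ be the part of the sum coming from outside $\gamma\sqcup\dots\sqcup\gamma^D$.
\end{proof}

Fix $c_0$. The space $[r]^{L_n}$ of colourings of $L_n$ is compact in the product topology. Let $\cD_n$ be the closure in it of the set of all $c_0\circ\sigma$ with $\sigma:L_n\to L$ triangular. If $c\in\cD_N$ and $\sigma:L_n\to L_N$ is triangular, then $c\circ\sigma\in\cD_n$. Every triangular embedding of $L_n$ extends to one of $L_{n+1}$, so by compactness every $c\in\cD_n$ extends to an element of $\cD_{n+1}$.

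Call a colouring $c$ of $L_n$ {\it aligned} if
$$
 c(F)=c(\lt F)\qquad\text{for all }F\in\cA_n .
$$
The {\it profile} of $c$ is the family $\kappa=(\kappa_S)_{\emptyset\ne S\subseteq[n]}$ of the functions $\kappa_S(\la)=c(\la x_S)$, $\la\in K^*$. Let $\cK_n$ be the set of profiles of the aligned elements of $\cD_n$. It is compact. The group $T_n=(K^*)^n$ acts on profiles by
$$
 (\tau\kappa)_S(\la)=\kappa_S(\tau_S\la),\qquad \tau_S=\prod_{j\in S}\tau_j .
$$

Let $\Gamma_n$ be the set of $K$--automorphisms $g$ of $L_n$ of the form
$$
 gx_j=\tau_jx_j+h_j,\qquad \tau_j\in K^*,\quad h_j\in\cH^1_{j-1}.
$$
Such a map $g$ preserves every space $\cH_j^e$, $j\le n$, and
$$
 g(x_jR+P)=x_j\,(\tau_j\,gR)+(h_j\,gR+gP).
$$
By induction on $j$, it maps $\cR_j$ and $\cA_j$ into themselves, and $\lt(gF)=\la\tau_Sx_S$ whenever $\lt F=\la x_S$. Therefore
\begin{equation}\label{f:Gamma}
 \text{if $c$ is aligned with profile $\kappa$, then $c\circ g$ is aligned with profile $\tau\kappa$.}
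\end{equation}
In particular, $\cK_n$ is $T_n$--invariant.

We first show that a variable can be added.

\begin{proposition}\label{p:extend}
For every $\kappa\in\cK_n$ there is $\kappa'\in\cK_{n+1}$ whose restriction to the subsets of $[n]$ lies in the orbit closure $\overline{T_n\kappa}$. In particular, all the sets $\cK_n$ are non--empty.
\end{proposition}

\begin{proof}
Write $t=x_{n+1}$. Let $Y$ be the set of $c\in\cD_{n+1}$ whose restriction to $L_n$ is aligned and has profile in $\overline{T_n\kappa}$. This set is closed and non--empty. For $e\ge0$ let $G_e$ be the set of automorphisms $g$ of $L_{n+1}$ with
$$
 g|_{L_n}\in\Gamma_n,\qquad gt=\mu t+Q,\quad \mu\in K^*,\ Q\in\cH_n^{>-e}.
$$
Then $G_0\subseteq G_1\subseteq\cdots$. By (\ref{f:Gamma}), $Y$ is invariant under $c\mapsto c\circ g$ for all these $g$. We shall pass to smaller and smaller non--empty closed subsets of $Y$.

\smallskip
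{\it Step 1: removing $P$.} For $0\le e\le n$ consider the property
\begin{equation}\tag{$A_e$}
 c(tR+P)=c(tR)\qquad\text{for all }R\in\cH_n^e\setminus\{0\},\ P\in\cH_n^{>0}.
\end{equation}
It is preserved by $G_e$. Indeed, for $g\in G_e$ each of $g(tR+P)$ and $g(tR)$ is the sum of $t\cdot\mu\,gR$ and an element of $\cH_n^{>0}$, because $Q\cdot gR\in\cH_n^{>0}$.

Let $Y_e$ be the closed set of those $c\in Y$ which satisfy $(A_e),\dots,(A_n)$, and let $Y_{n+1}=Y$. Then $Y_{e+1}$ is $G_e$--invariant. We claim that $Y_e\ne\emptyset$ if $Y_{e+1}\ne\emptyset$. By compactness it is enough to satisfy finitely many instances $(R_i,P_i)$ of $(A_e)$ inside $Y_{e+1}$.

Take $c\in Y_{e+1}$ and write $P_i=\sum_{k\ge1}P_{ik}$ with $P_{ik}\in\cH_n^k$. Colour $V=\cH_n^{>-e}$ by
$$
 \psi(v)=\big(c((t+v)R_i)\big)_i .
$$
The polynomials $Q_i(z)=\sum_{k\ge1}z^kP_{ik}/R_i$ have coefficients in $V$. Let $v$ and $d$ be given by Corollary \ref{c:vdW}, and define $g\in G_e$ by $gx_j=dx_j$ for $j\le n$ and $gt=d^{-e}(t+v)$. Then
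$$
 g(tR_i+P_i)=(t+v+Q_i(d))R_i,\qquad g(tR_i)=(t+v)R_i .
$$
So $c\circ g\in Y_{e+1}$ satisfies the given instances. This proves the claim, and hence $Y_0\ne\emptyset$. Note that $Y_0$ is $G_0$--invariant.

\smallskip
{\it Step 2: removing the sums inside $R$.} For $1\le j\le n$ consider the property
\begin{equation}\tag{$C_j$}
 c\big(t\,x_U(x_jR+H)\big)=c(t\,x_Ux_jR),
\end{equation}
required for all $U\subseteq\{j+1,\dots,n\}$, all non--zero homogeneous $R\in L_{j-1}$ and all $H\in\cH_{j-1}^{\deg R+1}$. Let $G'_j$ be the set of those $g\in G_0$ which multiply $t$ by a scalar and fix $x_{j+1},\dots,x_n$. Then $G'_0\subseteq G'_1\subseteq\cdots$. The property $(C_j)$ is preserved by $G'_{j-1}$, since such a $g$ merely replaces $(R,H)$ by $(\mu\,gR,\mu\,gH)$.

Let $Y'_j$ be the closed set of those $c\in Y_0$ which satisfy $(C_j),\dots,(C_n)$, and let $Y'_{n+1}=Y_0$. Then $Y'_{j+1}$ is $G'_j$--invariant. Suppose that $c\in Y'_{j+1}$, and take finitely many instances $(U_i,R_i,H_i)$ of $(C_j)$. Colour $V=\cH^1_{j-1}$ by
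$$
 \psi(v)=\big(c(t\,x_{U_i}R_i\,(x_j+v))\big)_i
$$
and apply Corollary \ref{c:vdW} to $Q_i(z)=zH_i/R_i$. Define $g\in G'_j$ by $gt=dt$ and $gx_j=(x_j+v)/d$, with all other variables fixed. Then
$$
 g\big(t\,x_{U_i}(x_jR_i+H_i)\big)=t\,x_{U_i}R_i\,(x_j+v+Q_i(d)),\qquad
 g(t\,x_{U_i}x_jR_i)=t\,x_{U_i}R_i\,(x_j+v).
$$
So $c\circ g\in Y'_{j+1}$ satisfies the given instances. By compactness $Y'_j\ne\emptyset$, and by downward induction $Y'_1\ne\emptyset$.

\smallskip
Let $c\in Y'_1$. An element of $\cA_{n+1}\setminus\cA_n$ has the form $tR+P$ with $R\in\cR_n$ and $P\in\cH_n^{>0}$. By Step 1 it has the colour of $tR$. If $R=x_jR'+H$, then $c(tR)=c(tx_jR')$ by $(C_j)$. We continue with $R'$ and $U=\{j\}$, and so on, and arrive at $c(tR)=c(t\lt R)$. Thus $c$ is aligned, and its profile is the required $\kappa'$. The last assertion follows by induction, since alignment is an empty condition for $n=0$.
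\end{proof}

The second operation is substitution of monomials. All of them except the last must have the same degree.

\begin{lemma}\label{l:subst}
Let $\kappa\in\cK_N$. Let $S_1,\dots,S_n\subseteq[N]$ be pairwise disjoint non--empty sets with $\max S_1<\dots<\max S_n$ and $|S_1|=\dots=|S_{n-1}|=e$. Put $S_D=\bigcup_{i\in D}S_i$. Then the profile $\kappa'_D=\kappa_{S_D}$, $\emptyset\ne D\subseteq[n]$, belongs to $\cK_n$.
\end{lemma}

\begin{proof}
We begin with an observation.

$(*)$ If $R\in\cR_k$, $a\le k$ and $x_a$ does not divide $\lt R$, then $x_aR\in\cR_k$ and $\lt(x_aR)=x_a\lt R$.

This is clear if $R\in\cR_{a-1}$. Otherwise $R=x_iR'+H$ with $i>a$. Then $x_aR=x_i(x_aR')+x_aH$, and $(*)$ follows by induction on $k$.

The embedding $\sigma x_i=x_{S_i}$ is triangular. It multiplies the degrees of homogeneous elements of $L_{n-1}$ by $e$. We claim that it maps $\cR_{n-1}$ into $\cR_N$ and $\cA_n$ into $\cA_N$, and that $\lt(\sigma F)=\sigma(\lt F)$. This is trivial for constants. Let $F=x_jR+P$ and $b=\max S_j$. Then $\sigma L_{j-1}\subseteq L_{b-1}$ and
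$$
 \sigma F=x_b\cdot\big(x_{S_j\setminus\{b\}}\,\sigma R\big)+\sigma P .
$$
By induction on $j$, we have $\sigma R\in\cR_{b-1}$ with leading term $\sigma(\lt R)$, and this term involves no variable with index in $S_j$. By $(*)$, the bracket lies in $\cR_{b-1}$ and has leading term $x_{S_j\setminus\{b\}}\sigma(\lt R)$. Also $\sigma P\in\cH_{b-1}^{>0}$. So $\sigma F\in\cA_N$ and $\lt(\sigma F)=\sigma(\lt F)$. If $F\in\cR_{n-1}$, then $\sigma F$ is homogeneous as well, and hence lies in $\cR_N$. This proves the claim.

Consequently, if $c\in\cD_N$ is aligned with profile $\kappa$, then $c\circ\sigma\in\cD_n$ is aligned with profile $\kappa'$.
\end{proof}

Proposition \ref{p:extend} moves the profile of the old variables inside its orbit closure, and this may destroy equalities $\kappa_S=\kappa_{S'}$ obtained earlier. The next lemma recovers them.

We use standard facts about the semigroup $\beta T$ of ultrafilters on a discrete group $T$ (see \cite[Chapters 1, 2, 4, 19]{HS}). Every non--empty closed subsemigroup of $\beta T$ contains an idempotent. Idempotents are ordered by $p\le q\iff p=pq=qp$. Below every idempotent there is a minimal one, and for a minimal idempotent $p$ the left ideal $\beta T\,p$ is minimal. Homomorphisms of groups extend to continuous homomorphisms of these semigroups. An action of $T$ on a compact space extends to $\beta T$ by $p\kappa=p\text{-}\lim_\tau\tau\kappa$, and $\beta T\kappa$ is the orbit closure of $\kappa$. The use of a minimal idempotent below is modelled on the algebraic proof of van der Waerden's theorem \cite{BFHK}.

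\begin{lemma}\label{l:keep}
For every $\kappa\in\cK_N$ there is $\kappa'\in\cK_{N+1}$ such that, for non--empty $S,S'\subseteq[N]$, the equality $\kappa_S=\kappa_{S'}$ implies $\kappa'_S=\kappa'_{S'}$.
\end{lemma}

\begin{proof}
Let $T=T_N$, and fix a minimal idempotent $\omega\in\beta K^*$. For non--empty $S\subseteq[N]$ let $\varphi_S:\beta T\to\beta K^*$ extend the homomorphism $\tau\mapsto\tau_S$. The set
$$
 \{p\in\beta T:\ \varphi_S(p)=\omega\text{ for all non--empty }S\}
$$
is a closed subsemigroup. It contains $\iota_1(\omega)\cdots\iota_N(\omega)$, where $\iota_j:K^*\to T$ are the coordinate embeddings. So it contains an idempotent $q$.

Let $p\le q$ be a minimal idempotent of $\beta T$. Then $\varphi_S(p)$ is an idempotent and $\varphi_S(p)\le\omega$, whence $\varphi_S(p)=\omega$. It follows that $(p\kappa)_S=\omega\kappa_S$ for all $S$. Therefore $p\kappa\in\cK_N$ satisfies all the equalities $\kappa_S=\kappa_{S'}$ which hold for $\kappa$.

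By Proposition \ref{p:extend}, some $\kappa''\in\cK_{N+1}$ restricts to $sp\kappa$ for some $s\in\beta T$. Since $\beta T\,p$ is a minimal left ideal, there is $s'\in\beta T$ with $s'sp=p$. Let $T$ act on $\cK_{N+1}$ through the first $N$ coordinates. Then $\kappa'=s'\kappa''$ lies in $\cK_{N+1}$ and restricts to $p\kappa$.
\end{proof}

Now we combine the two operations, following the general scheme of the proofs of Folkman's and Deuber's theorems. Suppose that the index set is divided into consecutive intervals, called {\it layers}. For a non--empty set $S$, let $S^+$ be its intersection with the last layer that it meets. Call a profile {\it layered} if $\kappa_S=\kappa_{S^+}$ for all $S$.

\begin{proposition}\label{p:layers}
For all $n,k\ge0$ and $N\ge1$ there is a layered profile in $\cK_{nN+k}$ with $n$ layers of size $N$ followed by one layer of size $k$.
\end{proposition}

\begin{proof}
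Let $\Phi(n,k)$ be this statement for all $N$. The statements $\Phi(0,k)$ say only that $\cK_k\ne\emptyset$. The statement $\Phi(n,0)$ follows from the statements $\Phi(n-1,k)$, $k\ge1$. So it remains to deduce $\Phi(n,k+1)$ from $\Phi(n,k)$ when $n\ge1$.

Fix $N$ and a finite set $\Lambda\subseteq K^*$. By compactness it is enough to find $\kappa'\in\cK_{nN+k+1}$ with $\kappa'_D(\la)=\kappa'_{D^+}(\la)$ for all $D$ and all $\la\in\Lambda$.

Put $\rho=r^{2^k|\Lambda|}$. By Gallai's theorem (see \cite{GRS}) there is $W$ such that every colouring of $\{k,\dots,W\}^n$ with $\rho^{k+1}$ colours contains a monochromatic set $a+e\{0,\dots,N+k\}^n$ with $e\ge1$. By repeated use of the product Ramsey theorem (see \cite{GRS}) there is $M$ with the following property. If $I_1,\dots,I_n$ are disjoint sets of size $M$ and the subsets of their union are coloured with $\rho$ colours, then there are $J_j\subseteq I_j$ of size $W$ such that the colour of a set $S\subseteq\bigcup_jJ_j$ depends only on its {\it size vector} $(|S\cap J_1|,\dots,|S\cap J_n|)$.

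By $\Phi(n,k)$ there is a layered profile with layers $I_1,\dots,I_n$ of size $M$ and a last layer $I=\{b_1<\dots<b_k\}$. By Lemma \ref{l:keep} there is $\kappa\in\cK_{nM+k+1}$ whose restriction to these layers is layered. Denote the new index by $b$. Give a set $S\subseteq\bigcup_jI_j$ the colour
$$
 \big(\kappa_{S\cup B\cup\{b\}}(\la)\big)_{B\subseteq I,\ \la\in\Lambda}.
$$
Choose $J_1,\dots,J_n$ as above. For $s\in\{0,\dots,W\}^n$ let $f(s)$ be the colour of the subsets of $\bigcup_jJ_j$ with size vector $s$. Put $\varepsilon=(1,0,\dots,0)$ and apply Gallai's theorem to the colouring $s\mapsto(f(s-i\varepsilon))_{0\le i\le k}$. We obtain $a$ and $e$ with $a_j+e(N+k)\le W$ for all $j$ and
\begin{equation}\label{f:Gallai}
 f(a+es-i\varepsilon)=f(a-i\varepsilon)\qquad\text{for }s\in\{0,\dots,N+k\}^n,\quad 0\le i\le k .
\end{equation}

There is enough room to choose the following pairwise disjoint sets:
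\begin{itemize}
\item a set $X\subseteq\bigcup_jJ_j$ with size vector $a$;
\item for each $j\le n$, sets $S_{j,1},\dots,S_{j,N}\subseteq J_j$ of size $e$ with increasing maxima;
\item sets $Z_1,\dots,Z_k\subseteq J_1$ of size $e-1$.
\end{itemize}
Apply Lemma \ref{l:subst} to the list
$$
 S_{1,1},\dots,S_{1,N};\quad\dots;\quad S_{n,1},\dots,S_{n,N};\quad
 Z_1\cup\{b_1\},\dots,Z_k\cup\{b_k\},\ X\cup\{b\}.
$$
The maxima increase along the list, and all the sets except the last have size $e$. (This is the purpose of the sets $Z_l$.) We obtain $\kappa'\in\cK_{nN+k+1}$, and we divide its indices into layers as the semicolons indicate.

Let $D$ be a non--empty set of indices of $\kappa'$. As in Lemma \ref{l:subst}, let $S_D$ be the union of the corresponding members of the list. If $b\notin S_D$, then $(S_D)^+=(S_{D^+})^+$ with respect to the old layers. Hence $\kappa'_D=\kappa'_{D^+}$.

Suppose that $b\in S_D$. Put $B=S_D\cap I$ and $i=|B|$, and let $s_j$ be the number of elements of $D$ in the $j$--th layer, $j\le n$. The part of $S_D$ lying in $\bigcup_jJ_j$ has size vector
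$$
 a+es+(e-1)i\varepsilon=a+e(s+i\varepsilon)-i\varepsilon .
$$
By (\ref{f:Gallai}), for $\la\in\Lambda$ the value $\kappa'_D(\la)$ is the $(B,\la)$--component of $f(a-i\varepsilon)$. This does not depend on $s$. Passing from $D$ to $D^+$ keeps $B$ and replaces $s$ by $0$, so $\kappa'_D(\la)=\kappa'_{D^+}(\la)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:formal}]
Let $\Lambda$ be the set of leading coefficients of the elements of $\cF$, and put $n=mr^{|\Lambda|}$. Proposition \ref{p:layers} with $N=1$ and $k=0$ gives $\kappa\in\cK_n$ such that $\kappa_S=\kappa_{\{\max S\}}$ for all $S$. By the pigeonhole principle, some $m$ of the functions $\kappa_{\{j\}}$ agree on $\Lambda$. Apply Lemma \ref{l:subst} to these $m$ singletons. We obtain an aligned $c\in\cD_m$ such that, for $\la\in\Lambda$, the colour $c(\la x_S)$ does not depend on $S$. Thus $c(F)$, $F\in\cF$, depends only on the leading coefficient of $F$. By the definition of $\cD_m$, the colouring $c$ agrees with some $c_0\circ\sigma$ on the finite set $\cF$.
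\end{proof}

It remains to specialize the variables.

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:finite}]
For a given $\sigma$, the colourings $c_0$ which satisfy the conclusion of Theorem \ref{t:formal} form an open subset of the compact space $[r]^L$. Hence there is a finite set $\Sigma$ of triangular embeddings such that, for every $r$--colouring of the finite set
$$
 E=\{\sigma F:\ \sigma\in\Sigma,\ F\in\cF\},
$$
some $\sigma\in\Sigma$ satisfies that conclusion. All these embeddings map $L_m$ into some $L_N$. Write all the functions $A_j,B_j$ from (\ref{f:triang}), for all $\sigma\in\Sigma$, as fractions. Let $\Delta\ne0$ be the product of all their denominators and of the numerators of the $A_j$. If $u\in K^N$ and $\Delta(u)\ne0$, then the point
$$
 a_\sigma(u)=\big((\sigma x_1)(u),\dots,(\sigma x_m)(u)\big)
$$
is defined, and $(\sigma F)(u)=F(a_\sigma(u))$.

Let $\chi$ be an $r$--colouring of $K$. Each $\sigma$ is injective and $K$ is infinite. So we can choose $u$ with $\Delta(u)\ne0$ such that, for each $\sigma\in\Sigma$, the values $(\sigma F)(u)$, $F\in\cF$, are distinct and non--zero. Colour $E$ by $h\mapsto\chi(h(u))$ and take the corresponding $\sigma$. The point $a=a_\sigma(u)$ proves Theorem \ref{t:main}.

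Now suppose that Theorem \ref{t:finite} is false. Then there are prime powers $q_\nu\to\infty$ and $r$--colourings $\chi_\nu$ of $\F_{q_\nu}$ for which fewer than $q_\nu^m/\nu$ points are {\it good}, that is, give a monochromatic set. Let $K$ be a non--principal ultraproduct of the fields $\F_{q_\nu}$. It is an infinite field. Over $K$ the members of $\cF$ are still admissible and have leading coefficient $1$. Take $\Sigma$, $E$ and $\Delta$ as above.

These objects involve finitely many elements of $K$. The relations $\Delta\ne0$ and $\sigma F=\sigma'F'$ (for those pairs for which equality holds) are first--order conditions on these elements. By \L o\'s's theorem, for infinitely many $\nu$ there are rational functions over $\F_q$, $q=q_\nu$, of the same form (\ref{f:triang}) and with the same bounds on degrees, which satisfy the same relations. We keep the notation $\Delta$ and $a_\sigma$ for them.

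For large $\nu$, at least $q^N/2$ points $u\in\F_q^N$ have $\Delta(u)\ne0$. For each such $u$, the rule $\sigma F\mapsto\chi_\nu(F(a_\sigma(u)))$ is a well--defined $r$--colouring of $E$. So $a_\sigma(u)$ is good for some $\sigma\in\Sigma$. On the other hand, for given $\sigma$ and $a$, at most $q^{N-m}$ of these points $u$ satisfy $a_\sigma(u)=a$. Indeed, by (\ref{f:triang}), the coordinates $u_{i_1},\dots,u_{i_m}$ are determined one after another by $a$ and the remaining coordinates. Hence there are at least $q^m/(2|\Sigma|)$ good points. For large $\nu$ this is a contradiction.
\end{proof}

\begin{note}\label{n:integers}
The family
$$
 \{x_3x_1+ix_2,\ \ x_3x_2+ix_1:\ i=0,1,2\}
$$
is partition regular over $\Q$ by Theorem \ref{t:main}, but it is not partition regular over $\N$. Colour a positive integer by its last non--zero ternary digit; this classical colouring is used for a similar purpose in \cite{Alweiss}. If $y,y+z,y+2z$ have one colour, then $v(z)>v(y)$, where $v$ is the $3$--adic valuation. A monochromatic copy of the family in $\N$ would therefore give both $v(x_2)>v(x_3x_1)\ge v(x_1)$ and $v(x_1)>v(x_3x_2)\ge v(x_2)$, which is impossible.
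\end{note}

\begin{note}
Give the variables arbitrary positive integer weights $w_1,\dots,w_m$. Theorem \ref{t:main} remains true if the polynomials $R$ in (\ref{f:adm}) are required to be homogeneous with respect to these weights instead of the usual degree. To see this, replace each $x_j$ by a product of $w_j$ consecutive new variables.
\end{note}

We finish with a question which our method does not settle. Is the family of {\it all} expressions built from $x_1,\dots,x_m$ with $+$ and $\times$, each variable being used at most once, partition regular over $\Q$? Theorem \ref{t:main} gives a positive answer for $m=3$. For $m=4$ it covers all such expressions simultaneously except $x_4(x_1+x_2x_3)$, $x_4(x_2+x_1x_3)$ and $x_4(x_3+x_1x_2)$. The obstacle is Step 1 of Proposition \ref{p:extend}, which needs one grading in which all the polynomials $R$ are homogeneous.

\end{document}
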